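\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\poly}{\mathrm{poly}}

\title{Markets with Traded Firms are PPA-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Computing an equilibrium of a market with separable, piecewise-linear concave (SPLC) utilities and production is PPAD-complete when the agents' shares in the firms are fixed. We determine the complexity of the problem when the shares of $J$ firms can be traded before one of $S$ states of the world is revealed. This is the standard model of general equilibrium with incomplete markets.

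We prove that computing an approximate equilibrium is PPA-complete. Hardness holds for three states, two firms and a constant error, in markets that have exact equilibria. It also holds for exchange economies with real assets. To our knowledge, this is the first competitive equilibrium problem shown to be PPA-complete. Unless $\mathrm{PPA}=\mathrm{PPAD}$, it cannot be reduced to computing Brouwer fixed points, Nash equilibria or Arrow-Debreu equilibria.

We further classify every fixed pair $S\ge J\ge1$. The problem is PPA-complete if $J\ge2$ and the number $S-J$ of missing markets is odd. It is PPAD-complete in all other cases.
\end{abstract}

\section{Introduction}

Garg and Vazirani \cite{GV} brought production into the complexity theory of market equilibria. For Arrow-Debreu markets \cite{AD} with separable, piecewise-linear concave (SPLC) utilities and production, they gave a complementary pivot algorithm and proved PPAD-completeness. Much of the picture has since been filled in. Exact equilibria under non-separable utilities are FIXP-hard \cite{GMVY}, as are those of Hylland-Zeckhauser markets \cite{LTY}. PPAD-hardness persists for constant errors \cite{Rub,DFHMfisher}, and linear Fisher markets for chores are CLS-complete \cite{KMN,LMTYZ}. Behind all of these problems stands the theorem of Brouwer or Kakutani, and so approximate equilibria can be found within PPAD. There is by now general machinery for such upper bounds \cite{EY,FHHH}.

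In the model of \cite{GV}, each agent holds fixed shares in the profits of the firms. In actual economies, shares are bought and sold, and agents use them to move wealth across time and across uncertain outcomes. If there are fewer securities than outcomes, markets are \emph{incomplete}. General equilibrium with incomplete markets is the main extension of the Arrow-Debreu model, and a foundation of finance and macroeconomics \cite{Radner,MS}. Its existence theory is unusual. Hart \cite{Hart} showed that equilibria can fail to exist, and the proofs that they exist generically use degree modulo 2 on Grassmannians in place of Brouwer's theorem \cite{DS,HLM,HMM}. Does this difference in proofs reflect a difference in complexity?

We show that it does. Take one market of the kind studied in \cite{GV} for today, and one for each of $S$ states of tomorrow, and let the shares of $J$ firms be traded today. We give a path-following algorithm which places the computation of an approximate equilibrium in PPA (Theorem \ref{thm.member}). We then prove that the problem is PPA-complete, already for $S=3$, $J=2$ and a constant error (Theorem \ref{thm.hard}). The hard markets avoid Hart's pathology: they have exact equilibria, and their dividend matrices are well conditioned in every approximate equilibrium. The firms may also be replaced by fixed bundles of goods, which gives the classical exchange economy with real assets.

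PPA contains PPAD, and the containment is strict relative to an oracle \cite{BCEIP}. Unless the two classes coincide, incomplete markets are therefore harder than complete ones. In particular, the approach of \cite{GV}, an efficiently constructed linear complementarity problem on which Lemke's scheme always succeeds, cannot extend to them.

Finally, we locate the boundary between the two classes (Theorem \ref{thm.dich}). For fixed $S\ge J\ge1$, and every sufficiently small constant error, the complexity is as follows.
\begin{center}
\begin{tabular}{|c|c|c|}\hline
 & $S-J$ even & $S-J$ odd\\ \hline
$J=1$ & PPAD-complete & PPAD-complete\\ \hline
$J\ge2$ & PPAD-complete & PPA-complete\\ \hline
\end{tabular}
\end{center}

\subsection{Salient features}

Trading shares gives the agents access to a subspace of $\R^S$, the span of the dividends. Suppose that all dividend vectors but one are fixed. Then the span is determined by a line in $\R^d$, where $d=S-J+1$. Since shares can be sold short, the agents' opportunities depend on this line and not on a direction along it. Their choices determine prices, and prices determine the remaining dividend vector. At an equilibrium, this vector lies on the line we started with.

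If $d$ is even, every vector of $\R^d$ can be turned through a right angle, continuously. So if a market could always choose a direction on the line, it could pay a dividend perpendicular to the line, and there would be no equilibrium. No continuous function makes such a choice. Our main construction is a fixed point system that does make it, at every fixed point except those which encode a solution of a given PPA instance. The system has exponentially many fixed points, each carrying a direction. As the line makes half a turn, they change places in pairs, following a matching on a set of odd size. The choice of direction breaks down only at an unmatched element.

We then have to build this system from agents, who see only prices. The market measures the span of the dividends through the cost of super-replicating a finite list of claims. It runs the fixed point system in today's prices, and it sets tomorrow's dividends by moving wealth into the appropriate states.

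For the upper bound, we follow a path through simplices on the manifold of pairs consisting of a subspace and $J$ vectors in it. Plane rotations describe this manifold as a cube with some faces glued, which gives a triangulation of polynomial description size for all $S$ and $J$. When $S-J$ is even the manifold is orientable, and the path has a direction.

\subsection{Related work}

Radner \cite{Radner} proved existence under bounds on short sales. Duffie and Shafer \cite{DS} proved generic existence without such bounds, by way of \emph{pseudo-equilibria}, in which the span is treated as a separate unknown. The underlying subspace fixed point theorem, and its relation to the theorems of Brouwer and Borsuk-Ulam, are studied in \cite{HLM,HMM}. Section \ref{sec.fp} is a quantitative version of this formulation. Homotopy algorithms for smooth economies were given by Brown, DeMarzo and Eaves \cite{BDE} and Schmedders \cite{Sch}, among others. We know of no earlier complexity classification for the model.

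The topological role of the parity of $S-J$ is known. Momi \cite{Momi} proved the index theorem for even $S-J$, and Predtetchinski \cite{Pred} derived it from the orientability of the pseudo-equilibrium manifold. Our PPAD upper bound is a computational counterpart of their results.

Versions of Sperner's lemma on non-orientable spaces, with colorings given by circuits, are PPA-complete \cite{Grigni,Deng}. So are Tucker's lemma \cite{ABB} and consensus halving \cite{FG}, the latter even with constant error \cite{DFHMppa}. The hairy ball theorem is PPAD-complete \cite{GH}. Our reduction borrows three ideas: embedding paths in a displacement field \cite{HPV}, confining prices to a band by regulating agents \cite{CDDT}, and purifying analog values before computing with them \cite{DFHMpure}.

\subsection{Organization of the paper}

Section \ref{sec.model} defines the model. Section \ref{sec.fp} expresses equilibria as subspace fixed points, and Section \ref{sec.alg} gives the algorithm and the upper bounds. Section \ref{sec.line} constructs the fixed point system that orients a line. Section \ref{sec.net} shows how to evaluate circuits by simple equations. Section \ref{sec.red} builds the market and proves the hardness results.

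\section{The Stock Market Model}\label{sec.model}

Throughout, $\|\cdot\|$ and $\dist$ refer to the maximum norm, $\|\cdot\|_F$ is the Frobenius norm, $e_s$ is the $s$th unit vector, and $[a]=\min\{1,\max\{0,a\}\}$. All input parameters are rational.

There are states $s=0,1,\dots,S$. State $0$ is today, and the others are the \emph{future states}. Every good belongs to one state. Each state $s$ has a distinguished good $m_s$, called \emph{money}, in terms of which its prices are expressed.

Agent $i$ has an endowment $w^i\ge0$ and an SPLC utility function, given as a list of segments. Each segment $k$ has a good, a slope $u_k>0$ and a length $l_k\in(0,\infty]$. A \emph{bundle} assigns an amount $x_k\in[0,l_k]$ to each of her segments, and has utility $\sum_k u_kx_k$. The probabilities of the states are absorbed in the slopes.

Firm $f$ has an SPLC technology, also given as a list of segments. Segment $k$ converts an amount $r_k\in[0,o_k]$ of a raw good $j_k$ into $\alpha_kr_k$ units of a good $j'_k$ of the same state. Capacities $o_k$ are finite. Production takes place once the state is known, so a firm simply maximizes its profit in each state. A firm may also hold an endowment $w^f\ge0$. A firm with an endowment and no technology is a \emph{real asset}. Agent $i$ initially owns a share $\theta^i_f\ge0$ of firm $f$, where $\sum_i\theta^i_f=1$. At prices $p$, the dividend of $f$ and the income of $i$ in state $s$ are
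\[
E^f_s(p)=p_s\cdot w^f_s+\sum_{k}o_k\max\{0,\alpha_kp_{j'_k}-p_{j_k}\},\qquad
I^i_s(p)=p_s\cdot w^i_s+\sum_f\theta^i_fE^f_s(p).
\]
Here the subscript $s$ restricts a vector to state $s$, and $k$ ranges over the segments of $f$ in that state.

Firms $1,\dots,J$ are \emph{listed}, where $1\le J\le S$. Claims to their future dividends are traded today at prices $q\in\R^J$, and short sales are allowed. If $V$ is the $S\times J$ matrix of these dividends, a net purchase $z\in\R^J$ results in the \emph{transfer}
\[
t(z)=(-q\cdot z,\ Vz)\in\R^{S+1}.
\]
The pair $(x,z)$ is \emph{affordable} for $i$ if, in each state $s$, the cost of $x$ is at most $I^i_s(p)+t_s(z)$. The \emph{excess demand} $Z_j$ is the amount of good $j$ consumed or used as a raw good, minus the amount produced or held as endowment.

\begin{definition}\label{def.eq}
An \emph{$\varepsilon$-equilibrium} consists of prices $p\ge0$ with $p_{m_s}=1$ for all $s$, share prices $q$, a matrix $V$, production plans $r$, and pairs $(x^i,z^i)$, such that:
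\begin{enumerate}
\item[(E1)] $|V_{sf}-E^f_s(p)|\le\varepsilon$ for all future states $s$ and listed firms $f$.
\item[(E2)] The profit on every production segment is within $\varepsilon$ of its maximum.
\item[(E3)] Each $(x^i,z^i)$ is affordable, and no affordable pair gives $i$ more than $\varepsilon$ extra utility.
\item[(E4)] $\sum_iz^i=0$.
\item[(E5)] $Z_j\le\varepsilon$ and $p_jZ_j\ge-\varepsilon$ for every good $j$.
\end{enumerate}
An \emph{exact equilibrium} is a $0$-equilibrium.
\end{definition}

These conditions can be checked in polynomial time by linear programming.

\subsection{Sufficiency conditions}

We assume that every good has a positive total endowment. We also assume that, in every state, every agent owns some money and has a segment of infinite length for money. From now on, a \emph{market} is an instance satisfying these two conditions.

\subsection{Traded shares and non-existence}

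The following example, modeled on Hart's \cite{Hart}, shows that a market need not have an exact equilibrium. Let $S=J=2$. Besides money there is one good $g$, in state $1$. Firm 1 holds one unit each of $m_1$ and $m_2$, and firm 2 holds one unit each of $g$ and $m_2$. Utilities are linear. Agent 1 owns $(1/4,1/4,4)$ units of $(m_0,m_1,m_2)$. Her slopes are $1$ for $m_0,m_2$ and $2$ for $m_1,g$. Agent 2 owns both firms and $10$ units of each money, and values only money, with slope $1$.

If $p_g\neq1$, then $V$ is invertible and the available transfers form a plane $\{t:\pi\cdot t=0\}$. We have $\pi>0$, since otherwise utility is unbounded. All $\pi_s$ are equal, since otherwise agent 2 buys none of the most expensive money and agent 1 can afford only $4.5$ units of it. So agent 1 spends $4.5$ in state $1$, and the market for $g$ cannot clear at $p_g\ne1$.

If $p_g=1$, both shares pay $(1,1)$. To buy the unit of $g$, agent 1 needs at least $3/4$ of a share, so a share costs at most $1/3$. At this price agent 2 does not sell.

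Thus some relaxation is needed to obtain a total search problem. Condition (E1) plays the part of the small perturbation of the data in the generic existence theorem of \cite{DS}. Our hardness result does not depend on it, as the hard markets will have exact equilibria.

\section{Equilibria as Subspace Fixed Points}\label{sec.fp}

Let $\Gr$ be the set of $J$-dimensional subspaces of $\R^S$. We represent a subspace by its orthogonal projection matrix. Let
\[
\CN=\{(L,Y):\ L\in\Gr,\ Y\in\R^{S\times J},\ \text{all columns of $Y$ lie in $L$}\}.
\]
In this section and the next, $\poly$ denotes a polynomial in the size of the market and of $\varepsilon$, written in binary. The next lemma follows \cite{DS} and uses Cass's device \cite{Cass} of giving one agent complete markets.

\begin{lemma}\label{lem.fp}
Given a market with $m$ goods and $\varepsilon>0$, one can construct a number $\eta=2^{-\poly}$ and maps
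\[
\Phi:\Gr\times[-2,2]^m\to[-1,1]^m,\qquad W:[-2,2]^m\to\R_+^{S\times J},\qquad \|W\|_F\le1/4,
\]
with the following properties. The maps can be evaluated in polynomial time at rational arguments. A change of $\delta\le1$ in the argument changes their values by at most $2^{\poly}\sqrt\delta$. Finally, an $\varepsilon$-equilibrium can be computed in polynomial time from any rational $(L,Y)\in\CN$ and $\xi$ satisfying
\begin{equation}\label{eq.fp}
\|\Phi(L,\xi)-\xi\|\le\eta,\qquad\|W(\xi)-Y\|\le\eta.
\end{equation}
\end{lemma}

\begin{proof}
In this proof, $O(\cdot)$ and $\Omega(\cdot)$ hide factors that are at most exponential in a polynomial of the market size, and that do not depend on $\eta$.

\medskip\noindent{\bf The maps.}
Let $P$ be the Euclidean projection onto the unit simplex of $\R^m$. We regard $\rho=P(\xi)$ as a vector of present-value prices. Let $U\ge1$ bound the total endowment plus the largest possible output of any good. Agent $i$ solves
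\begin{equation}\label{eq.qp}
\begin{array}{ll}
\text{maximize}& u\cdot x-\eta\sum_kx_k^2\\[2pt]
\text{subject to}& 0\le x_k\le\min\{l_k,2U\},\qquad \sum_{s=0}^S\tau_s=0,\qquad(\tau_1,\dots,\tau_S)\in L,\\[2pt]
&\text{cost of $x$ in state $s$ at prices $\rho$}\ \le\ I^i_s(\rho)+\eta+\tau_s\quad\text{for all $s$},
\end{array}
\end{equation}
except that the constraint involving $L$ is dropped for agent $1$. This is a convex quadratic program, so it can be solved exactly in polynomial time. Its optimal bundle $x^i$ is unique. Let $\tau^i$ be an accompanying transfer. Run each production segment at level $r_k=o_k[(\alpha_k\rho_{j'_k}-\rho_{j_k})/\eta]$, which loses $O(\eta)$ in profit. With $Z$ the resulting excess demand, put
\[
\Phi(L,\xi)=P(\rho+Z),\qquad W(\xi)_{sf}=E^f_s(\rho)/B,
\]
where $B=O(1)$ is large enough to make $\|W\|_F\le1/4$.

Suppose $(L,\rho)$ changes by $\delta$. Feasible transfers have size $O(1)$. So a feasible solution of (\ref{eq.qp}) becomes feasible for the new data if we project $(\tau_1,\dots,\tau_S)$ onto the new subspace, reset $\tau_0$, and scale the solution by $1-O(\delta/\eta)$. The same holds in the other direction. Hence the optimal value changes by $O(\delta/\eta)$, and by strong concavity $x^i$ changes by $O(\sqrt\delta/\eta)$. This gives the continuity bound.

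\medskip\noindent{\bf Market clearing.}
Assume (\ref{eq.fp}). Since $P$ is non-expansive and fixes $\Phi=\Phi(L,\xi)$, we have $\|\Phi-\rho\|=O(\eta)$. Summing the budget constraints gives $\rho\cdot Z\le O(\eta)$. The projection inequality $(\rho+Z-\Phi)\cdot(e_j-\Phi)\le0$ then gives $Z_j\le O(\eta)$ for all $j$. In particular, no $x^i_k$ reaches $2U$.

All budget constraints are therefore tight, as an agent could otherwise buy more money. It follows that $\rho\cdot Z\ge0$, and hence $|\rho_jZ_j|=O(\eta)$ for all $j$. Summing the tight constraints of one state gives $\|\sum_i\tau^i\|=O(\eta)$.

\medskip\noindent{\bf The price of money.}
Let $\pi_s=\rho_{m_s}$. Some good has price at least $1/m$, so some agent has total income $\Omega(1)$. She spends all of it and buys only $O(1)$ units, so she buys a good whose price is $\Omega(1)$. Shifting spending from this good to the money of the same state $s$ does not help her, so $\pi_s=\Omega(1)$. Agent $1$ owns some $m_s$, so the same argument applies to her. As she can shift spending to any state, $\pi_s=\Omega(1)$ for all $s$.

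\medskip\noindent{\bf The equilibrium.}
Let $Y_L$ be a matrix with entries in $[-1,1]$ whose columns form a basis of $L$. A nonzero polynomial of degree $J$ has at most $J$ roots. Hence the columns of $Y'=BY+\gamma Y_L$ span $L$ for some $\gamma\in\{0,\eta/J,\dots,\eta\}$. Put
\[
p_j=\rho_j/\pi_s\ \ \text{for $j$ in state $s$},\qquad V_{sf}=Y'_{sf}/\pi_s,\qquad q_f=\textstyle\sum_{s\ge1}Y'_{sf}/\pi_0 .
\]
Then the vectors $(\pi_st_s(z))_s$ are exactly the transfers $\tau$ with $\sum_s\tau_s=0$ and $(\tau_1,\dots,\tau_S)\in L$. For $i\ne1$ let $z^i$ correspond to $\tau^i$, and let $z^1=-\sum_{i\ne1}z^i$. All budgets now hold up to $O(\eta)$. Incomes are $\Omega(1)$ in every state, so scaling all pairs $(x^i,z^i)$ by a common factor $1-O(\eta)$ makes them affordable. Condition (E4) holds exactly, and (E1), (E2) and (E5) hold with error $O(\eta)$.

It remains to check optimality. Any affordable bundle $x'$ is feasible in (\ref{eq.qp}), apart from the bounds $2U$. These bounds are slack at the optimal solution $x^i$, so $(u-2\eta x^i)\cdot(x'-x^i)\le0$. Since all slopes are $\Omega(1)$, this gives $(1-O(\eta))\,u\cdot x'\le u\cdot x^i=O(1)$. Thus (E3) holds with error $O(\eta)$. We choose $\eta$ so that all errors are at most $\varepsilon$.
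\end{proof}

\section{Algorithm}\label{sec.alg}

We solve (\ref{eq.fp}) by simplicial pivoting. For this we need a description of $\CN$ by simplices. Let $N=SJ$, which is the dimension of $\CN$, and let $\Delta=\{u:1\ge u_1\ge\dots\ge u_N\ge0\}$. Each facet of $\Delta$ is parametrized by the analogous simplex of dimension $N-1$, by inserting a $1$, repeating a coordinate, or appending a $0$.

\begin{definition}
An \emph{atlas} is a finite family of maps $\kappa:\Delta\to\CN$, called \emph{cells}, together with a partial pairing of their facets, such that:
\begin{enumerate}
\item[(A1)] Paired facets are equal as parametrized maps. On unpaired facets, $\|Y\|_F\ge1/2$.
\item[(A2)] There are a cell $\kappa^\circ$, a point $u^\circ$, numbers $r,r'>0$, a matrix $Y^\circ$ with $\|Y^\circ\|_F\le1/4$, and an invertible linear map $A$, as follows. The ball of radius $2r$ about $u^\circ$ is interior to $\Delta$, and on this ball $\kappa^\circ$ satisfies $\|A(Y-Y^\circ)-(u-u^\circ)\|\le r/4$. At all points of all cells, except those of $\kappa^\circ$ with $\|u-u^\circ\|\le r$, we have $\|Y-Y^\circ\|\ge r'$.
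\item[(A3)] The pairing and the rational data in (A2) are computable in polynomial time. The cells have names of polynomial length and are $2^{\poly}$-Lipschitz. Their values can be approximated by rational points of $\CN$, to any number of bits, in polynomial time, with the same answer at identified points.
\end{enumerate}
The atlas is \emph{oriented} if its cells are given orientations that induce opposite orientations on paired facets.
\end{definition}

\begin{lemma}\label{lem.path}
Given an atlas, solving (\ref{eq.fp}) is in PPA. Given an oriented atlas, it is in PPAD.
\end{lemma}

\begin{proof}
For each cell take a copy of $\Delta\times[-2,2]^m\times[0,1]$, with coordinates $(u,\xi,\lambda)$. Give it the Freudenthal triangulation of mesh $h=2^{-\poly}$, with $u^\circ$ on the grid. This triangulation is cut out by the hyperplanes on which a coordinate, or a difference of two coordinates, is a multiple of $h$. So the triangulations agree on paired facets, along which we glue the copies.

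To a vertex with $\kappa(u)=(L,Y)$, computed to within $h$, assign the vector
\[
\Psi=\Big(A\big(Y-(1-\lambda)Y^\circ-\lambda W(\xi)\big),\ \ \xi-\lambda\Phi(L,\xi)\Big)\in\R^{N+m}.
\]
There is one exception. Call a vertex \emph{special} if $\kappa=\kappa^\circ$, $\lambda=0$ and $\|(u-u^\circ,\xi)\|\le r$. At special vertices put $\Psi=(u-u^\circ,\xi)$. Label each vertex with the first index $i$ such that $\Psi_i>0$, or with $0$ if there is none.

A \emph{door} is a simplex of codimension one that carries all labels $0,\dots,N+m$. On a door, each coordinate of $\Psi$ takes both a positive and a non-positive value. So on a door without special vertices, $\|\Psi\|\le2^{\poly}\sqrt h$. Take $h$ small. Then a door at $\lambda=1$ gives a solution of (\ref{eq.fp}), and there is no door over an unpaired facet or at $\|\xi\|=2$.

We claim that there is exactly one door at $\lambda=0$. By (A2), any such door has a special vertex. If it also had a non-special one, some coordinate of $(u-u^\circ,\xi)$ would exceed $r-h$ in absolute value on the whole door. By (A2), that coordinate of $\Psi$ would have a constant, strict sign, which is impossible. So all its vertices are special. In the coordinates $(u-u^\circ,\xi)$, they form an increasing chain from some point $v$ to $v+h\one$. Label $0$ forces $v\le0$, and the other labels force $v+h\one>0$. Hence $v=0$. The labels are distinct exactly when the coordinates are raised from last to first. This proves the claim.

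Every full-dimensional simplex has zero or two doors, and every door off the boundary joins two simplices. So the doors link up into paths and cycles. One end of a path is known, and all other ends are solutions. This is a problem in PPA \cite{Pap}, and the algorithm follows the path from the known end.

If the atlas is oriented, then the simplices are coherently oriented. Orient each door by the order of its labels. This agrees with the boundary orientation for exactly one of the two doors of a simplex, and for exactly one of the two simplices at an interior door. So the paths can be directed locally, and the problem is in PPAD.
\end{proof}

\subsection{An atlas for all $S$ and $J$}

\begin{lemma}\label{lem.atlas}
There is an atlas, computable uniformly in $S$ and $J$.
\end{lemma}

\begin{proof}
Let a point $\zeta\in[-1,1]^N$ list a number $a_{ji}$ for each $j\le J$ and $j<i\le S$, and the entries of an upper triangular $S\times J$ matrix $R$. Let $Q_{ji}(a)$ be the rotation of the coordinate plane $(j,i)$ through the angle $2\arctan a$. Its entries are rational functions of $a$. Let $Q$ be the product of the matrices $Q_{ji}(a_{ji})$ in lexicographic order. Map $\zeta$ to $(L,Y)$, where $Y=QR$ and $L$ is spanned by the first $J$ columns of $Q$. The images of $\Delta$ under signed permutations of coordinates triangulate the cube, and we take them as the cells. Facets inside the cube are paired in the obvious way.

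We have $Q_{ji}(1)=Q_{ji}(-1)D$, where $D$ negates coordinates $j$ and $i$. Moving $D$ to the right past another rotation either preserves or negates its angle. At the end, $D$ negates two rows of $R$, and it does not affect $L$. Thus negating a fixed set of coordinates of $\zeta$ maps the face $a_{ji}=1$ to the face $a_{ji}=-1$ and preserves $(L,Y)$. We use this map to pair the facets in these faces. On the remaining faces, $\|Y\|_F=\|R\|_F\ge1$. This proves (A1).

For (A2), let $\kappa^\circ$ be the cell $\zeta=u$. Let $u^\circ_k=(N+1-k)/(4N^2)$, and let $Y^\circ$ be the value of $Y$ there. Then $\|Y^\circ\|_F\le1/4$. We recover $\zeta$ from $Y$ by removing the rotations one at a time from the left. Just before $Q_{ji}$ is removed, entries $(j,j)$ and $(i,j)$ of the current matrix are $b\cos\varphi_{ji}$ and $b\sin\varphi_{ji}$. Here the $\varphi$'s are the angles and $b=R_{jj}\prod_{i'>i}\cos\varphi_{ji'}$. If the first entry is nonzero, the ratio of the two determines $a_{ji}$.

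At $u^\circ$, all these first entries are at least $2^{-\poly}$. So on a ball of radius $2^{-\poly}$ about $Y^\circ$, the procedure is a $2^{\poly}$-Lipschitz map, and it recovers every $\zeta$ whose image lies in that ball. Consequently the derivative of $Y$ at $u^\circ$ has an inverse $A$ of norm at most $2^{\poly}$. Taylor's theorem gives a suitable $r=2^{-\poly}$, and the Lipschitz bound gives $r'=2^{-\poly}$. The cells can be evaluated exactly, so (A3) holds.
\end{proof}

\subsection{An even number of missing markets}

\begin{lemma}\label{lem.orient}
For all fixed $S,J$ with $S-J$ even, there is an oriented atlas.
\end{lemma}

\begin{proof}
The space $\CN$ is the sum of $J$ copies of the tautological bundle $L$ over $\Gr$. Its tangent bundle is the pullback of $\mathrm{Hom}(L,L^\perp)\oplus L^{\oplus J}$. Since $w_1(L^\perp)=w_1(L)$, its first Stiefel-Whitney class is $((S-J)+J+J)\,w_1(L)=0$. Hence $\CN_1=\{(L,Y)\in\CN:\|Y\|_F\le1\}$ is a compact orientable manifold with boundary.

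Choose a rational $Y^\circ$ of rank $J$ with $\|Y^\circ\|_F\le1/4$. It determines a unique point $n^\circ\in\CN_1$, near which $Y$ is a coordinate system. Let $\kappa^\circ$ be a small rational simplex, affine in $Y$, with barycenter $Y^\circ$. With the appropriate orientation, the fundamental class in $H_N(\CN_1,\partial\CN_1;\mathbb Z)$ restricts to the class of $\kappa^\circ$ in $H_N(\CN_1,\CN_1\setminus\{n^\circ\};\mathbb Z)$. So it is represented by $\kappa^\circ$ plus a signed sum of singular simplices that avoid $n^\circ$. Take all these simplices as cells. Their facets outside $\partial\CN_1$ cancel in pairs. This gives an orientation, (A1) and (A2), and we may choose $r'$ so that the estimates on the cells hold with slack.

To obtain (A3), view $\CN$ as a set of pairs of matrices. Triangulate $\Delta$ with a fixed fine Freudenthal mesh. Move the images of the vertices to nearby rational pairs with symmetric first component, treating equal images equally, and interpolate linearly. Then return to $\CN$ as follows: given a pair $(P',Y')$, let $L$ be spanned by the top $J$ eigenvectors of $P'$, and project the columns of $Y'$ onto $L$. Since $P'$ is close to a projection, it has a constant spectral gap. So this map is Lipschitz and can be approximated in polynomial time. The new cells are uniformly close to the old ones and agree on paired facets. They form a fixed finite list, so (A3) holds.
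\end{proof}

If $J=1$, we may take $Y=W(\xi)+\eta\one$, which is a positive vector, and let $L$ be its span. Then (\ref{eq.fp}) asks for an approximate Brouwer fixed point in $\xi$ alone, a problem in PPAD \cite{Pap,EY}. Together with Lemmas \ref{lem.fp}, \ref{lem.path}, \ref{lem.atlas} and \ref{lem.orient}, this gives:

\begin{theorem}\label{thm.member}
Every market has an $\varepsilon$-equilibrium for every $\varepsilon>0$. Computing one, with $S$, $J$ and $\varepsilon$ part of the input and $\varepsilon$ in binary, is in PPA. The problem is in PPAD if $J=1$, and also for all fixed $S,J$ with $S-J$ even.
\end{theorem}

\section{Orienting a Line}\label{sec.line}

We start from the PPA-complete problem \textsc{Lonely} \cite{Pap,BCEIP}: given a circuit that defines an involution $\mu$ of the odd set $\{-1,1\}^n\setminus\{\one\}$, find a fixed point of $\mu$. We may assume that $n$ is even. Otherwise add a coordinate, use the given involution on the strings $(v,1)$, and match $(v,-1)$ with $(-v,-1)$.

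Extend $\mu$ to $\{-1,0,1\}^n$ by matching $\one$ with $0$, and matching every other vector $v$ that has a zero coordinate with $-v$. This adds no fixed points. Let $X=[-2,2]^n\times[-2,2]^n$. We say that $\xi\in X$ \emph{reveals a solution} if it is within $1/10$ of a point $(v,0)$ with $\mu(v)=v$.

\begin{lemma}\label{lem.coin}
There are maps $G:[-1,1]^2\times X\to X$ and $C:[-1,1]^2\times X\to[-1,1]$, computable in polynomial time and Lipschitz with an absolute constant, such that
\[
G(-b,\xi)=G(b,\xi),\qquad C(-b,\xi)=-C(b,\xi).
\]
Moreover, whenever $\|b\|=1$ and $\|G(b,\xi)-\xi\|\le1/20$:
\begin{enumerate}
\item[(a)] either $|C(b,\xi)|=1$ or $\xi$ reveals a solution;
\item[(b)] if $|b_1|=1$, then $|C(b,\xi)|=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We build a loop of vector fields $F_t$ and colorings $c_t$, for $t\in[0,4]$.

\medskip\noindent{\bf The base field.}
Let $f(a)$ equal $a+1$ for $a\le-1/2$, equal $-a$ for $|a|\le1/2$, and equal $a-1$ for $a\ge1/2$. Put $F(\xi',\xi'')=(f(\xi'_1),\dots,f(\xi'_n),\xi'')$. The zeros of $F$ are the points $(v,0)$ with $v\in\{-1,0,1\}^n$, and $\|F(\xi)\|$ is the distance from $\xi$ to the nearest zero. Also $\xi-F(\xi)\in X$. Within distance $1/2$ of $(v,0)$ we have $F(\xi)=A_v(\xi-(v,0))$. Here $A_v$ is diagonal, with $-1$ in the positions $i\le n$ where $v_i=0$, and $1$ elsewhere.

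\medskip\noindent{\bf Moving the zeros.}
Let $\gamma_v(t)$ be the piecewise-linear path that visits
\[
(v,0),\qquad(v,v),\qquad(\mu(v),v),\qquad(\mu(v),0),\qquad(\mu(v),0)
\]
at times $0,1,2,3,4$. On $[0,1]$ its first half is $v$, on $[1,2]$ its second half is $v$, and on $[2,4]$ its first half is $\mu(v)$. So at any time, the points $\gamma_v(t)$ are at distance at least $1$ from each other. If one of them is within $0.4$ of a given $\xi$, it can be found by rounding half of $\xi$ and evaluating $\mu$.

Next we define matrices $A_v(t)$, equal to $A_v$ for $t\le1$ and to $A_{\mu(v)}$ for $t\ge2$. Unless $v\in\{0,\one\}$, these two are equal and we keep $A_v(t)$ constant. For $v\in\{0,\one\}$, split the first $n$ coordinates into pairs. On each pair, pass between $I$ and $-I$ through the matrices $\left(\begin{smallmatrix}a&-a'\\a'&a\end{smallmatrix}\right)$, where $a$ moves linearly between $1$ and $-1$ and $a'=1-|a|$. In all cases
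\begin{equation}\label{eq.cond}
\|y\|/2\le\|A_v(t)y\|\le\|y\|\qquad\text{for all }y.
\end{equation}
With $\psi(a)=[4-10a]$, define
\[
F_t(\xi)=F(\xi)+\sum_v\psi\big(\|\xi-\gamma_v(t)\|\big)\,\Big(A_v(t)\big(\xi-\gamma_v(t)\big)-F(\xi)\Big).
\]
At most one term of the sum is nonzero. We have $F_t=F$ for $t=0$ and for $t\in[3,4]$. At other times $F_t$ may have additional zeros, far from all the $\gamma_v(t)$. These will do no harm.

\medskip\noindent{\bf Colors.}
Let $\sigma(v)=1$ if $v\le\mu(v)$ lexicographically, and $\sigma(v)=-1$ otherwise. With $\chi(a)=[2-10a]$, define
\begin{align*}
c_t(\xi)&=1+\sum_v\chi\big(\|\xi-\gamma_v(t)\|\big)\,(\sigma(v)-1)&&\text{for }t\in[0,3],\\
c_t(\xi)&=(4-t)\,c_3(\xi)-(t-3)\,c_0(\xi)&&\text{for }t\in[3,4].
\end{align*}
Let $G_t(\xi)$ be $\xi-F_t(\xi)$ with each coordinate truncated to $[-2,2]$. Suppose that $\|G_t(\xi)-\xi\|\le1/20$.

If $t\le3$, then $|c_t(\xi)|=1$. Otherwise $0.1<\|\xi-\gamma_v(t)\|<0.2$ for some $v$. Then $1/20<\|F_t(\xi)\|<0.2$ by (\ref{eq.cond}), and no truncation occurs, which is a contradiction.

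If $t\ge3$, then $\xi$ is within $1/20$ of some $(v,0)$. So $c_t(\xi)=(4-t)\sigma(\mu(v))-(t-3)\sigma(v)$. This equals $-\sigma(v)$ unless $\mu(v)=v$, in which case $\xi$ reveals a solution.

\medskip\noindent{\bf Closing the loop.}
Since $G_4=G_0$ and $c_4=-c_0$, we can extend both by $G_{t+4}=G_t$ and $c_{t+4}=-c_t$. Let $b(t)$ traverse the boundary of $[-1,1]^2$ counterclockwise at unit speed, starting from $(1,-1)$. Then $b(t+4)=-b(t)$, and the sides $|b_1|=1$ correspond to $t\in[0,2]\cup[4,6]$. For $a\in[0,1]$ put
\[
G(a\,b(t),\xi)=a\,G_t(\xi),\qquad C(a\,b(t),\xi)=a\,c_t(\xi).
\]
The symmetries, (a) and (b) follow. All ingredients are bounded and Lipschitz with absolute constants, and the terms of each sum have disjoint supports. Hence $G$ and $C$ are Lipschitz with an absolute constant.
\end{proof}

For even $d$ and $\omega\in\R^d$, let $\omega^\perp=(-\omega_2,\omega_1,\dots,-\omega_d,\omega_{d-1})$. This is where the parity of $d$ is used.

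\begin{lemma}\label{lem.line}
Let $d\ge2$ be even. There are maps $\Gamma(\omega,\xi)\in X^{d-1}$ and $D(\omega,\xi)\in[-1,1]^d$, defined for $\omega\in[-1,1]^d$ and $\xi=(\xi^2,\dots,\xi^d)\in X^{d-1}$, that are unchanged when $\omega$ is negated. They are computable in polynomial time, and their Lipschitz constants depend only on $d$. Whenever $\|\omega\|=1$ and $\|\Gamma(\omega,\xi)-\xi\|\le1/20$:
\begin{enumerate}
\item[(a)] either $\dist(D(\omega,\xi),\R\omega)\ge1/d$ or some $\xi^j$ reveals a solution;
\item[(b)] $\|D(\omega,\xi)\|\ge1/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi_1=\omega_1$ and $\phi_j=C((\phi_{j-1},\omega_j),\xi^j)$ for $j=2,\dots,d$. Each $\phi_j$ is odd in $\omega$. With $\phi=\phi_d$, put
\[
\Gamma=\big(G((\phi_{j-1},\omega_j),\xi^j)\big)_{j=2}^d,\qquad D=\big(\phi\,\omega+(1-|\phi|)\,e_1\big)^\perp .
\]
Both are even in $\omega$. Choose $j$ with $|\omega_j|=1$.

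If no solution is revealed, Lemma \ref{lem.coin}(a) gives $|\phi_j|=|\phi_{j+1}|=\dots=|\phi_d|=1$. Then $D=\pm\omega^\perp$, whose Euclidean distance from $\R\omega$ is at least $1$. This proves (a).

If $j=1$, Lemma \ref{lem.coin}(b) gives $|\phi|=1$, and so $\|D\|=1$. If $j\ne1$, coordinates $j$ and $1$ of $\phi\omega+(1-|\phi|)e_1$ show that $\|D\|\ge\max\{|\phi|,1-2|\phi|\}\ge1/3$.
\end{proof}

\section{Networks}\label{sec.net}

A \emph{network} is a set of real variables. Some are \emph{inputs}, and each of the others has one equation
\begin{equation}\label{eq.gate}
y_g=\Big[a_g-\sum_ka_{gk}\,y_k\Big].
\end{equation}
In an \emph{$\eta$-solution}, all variables lie in $[-\eta,1+\eta]$ and all equations hold up to $\eta$. A family of networks is \emph{bounded} if its coefficients come from a fixed finite set, each equation has a bounded number of variables, and each variable occurs in a bounded number of equations.

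We can always arrange that $a_{gk}\ge0$. To do so, introduce $\bar y_k=[1-y_k]$ and substitute $1-\bar y_k$ for $y_k$ where needed. In a bounded family, this changes the required accuracy by a constant factor. The next lemma adapts the purification technique of \cite{DFHMpure}.

\begin{lemma}\label{lem.net}
Fix an integer $K\ge1$. Let $\beta=1/K$ and $\Lambda=\{0,\beta,\dots,1\}$. There is an $\eta>0$ such that the following holds. From a Boolean circuit computing $f:\Lambda^a\to\Lambda^{a'}$, one can build in polynomial time a bounded network with $a$ inputs $y$ and $a'$ designated outputs. In every $\eta$-solution, output $k$ is within $\beta$ of the smallest interval containing
\[
\{f_k(\hat y):\ \hat y\in\Lambda^a,\ \|\hat y-y\|\le2\beta\}.
\]
\end{lemma}

\begin{proof}
Let $\eta\le\beta/10$, and call a value \emph{Boolean} if it is within $\eta$ of $0$ or $1$. The equations with right sides
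\[
[2-3y],\qquad[3y+3y'-1],\qquad[3y+3y'-4]
\]
compute NOT, OR and AND. The last two give the correct Boolean output even when only one input is Boolean, if that input determines the answer. A \emph{purifier} has two outputs, $[6y-1]$ and $[6y-4]$. At least one of them is Boolean, and both copy $y$ if $y$ is Boolean. So a binary tree of purifiers has at most one non-Boolean leaf. We also use such trees to bound the fan-out.

Write each input $y_i$ in unary, using the values $[Ky_i-l+1]$ for $l=1,\dots,K$. At most one of them is not Boolean. However that one is replaced by a bit, $\beta$ times the number of ones is within $2\beta$ of $y_i$. Make $2a+1$ copies of each of these values by purifier trees. This gives $2a+1$ copies of the whole input, of which at least $a+1$ are entirely Boolean.

On each copy, run a circuit that counts the ones, evaluates $f$, and writes each $f_k$ in unary. Combine the copies of each output bit by a monotone majority circuit, for instance a sorting network. If all the entirely Boolean copies agree on a bit, then the combined bit is Boolean and has this value. Indeed, by induction, a monotone gate is within $\eta$ of $1$ if it would evaluate to $1$ with all non-Boolean inputs set to $0$, and dually for $0$. Output $k$ is $\beta$ times the sum of its $K$ combined bits, truncated to $[0,1]$. It lies within $2\eta$ of the stated interval.
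\end{proof}

\section{Reduction: Parity Arguments to Stock Markets}\label{sec.red}

Fix $S>J\ge2$ and let $d=S-J+1$. Consider a bounded network with all $a_{gk}\ge0$. Suppose that each input $y_h$ is indexed by a vector $h\in[-1,1]^S$, called a \emph{claim}, and that $d$ variables $y_{g'_1},\dots,y_{g'_d}$ are distinguished. We build a market from it, using two small constants: first we choose $\delta$, and then $\varepsilon$. In this section $O(\cdot)$ hides constants that may depend on $S$, on the bounds of the network and on $\delta$. They do not depend on $\varepsilon$ or on the size of the network.

\subsection{The market}

\noindent{\bf Goods.}
Besides money, there is a \emph{signal good} in state $0$ for each variable of the network, and a signal good $g_s$ in each state $s=1,\dots,d$. A signal good $g$ represents the value $y_g=(p_g-1)/\delta$.

\medskip\noindent{\bf Firms.}
There are $J$ firms, all listed. Firm $1$ holds one unit of money in every future state. Firm $2$ holds one unit of $g_s$ for $s=1,\dots,d$, and $1+\delta/2$ units of money in each state $s>d$. Firm $f\ge3$ holds one unit of money in state $d+f-1$. We will later replace these endowments by production.

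\medskip\noindent{\bf Relays.}
Each signal good is the \emph{target} of one agent, called its relay. She has a segment of slope $1$ and length $4$ for her target, and an infinite segment of slope $\varepsilon$ for each money. She also has some \emph{needs}, which are segments of slope $50S$. She owns one unit of money in each future state and $w_0$ units today. There are three kinds of relays.
\begin{itemize}
\item A \emph{gate} targets a variable $g$ with equation (\ref{eq.gate}). She needs $a_{gk}$ units of each good $k$, and one unit of money in each future state. She has $w_0=1+\delta a_g+\sum_ka_{gk}$.
\item A \emph{probe} targets an input $h$. She needs $1+\delta h_s/(4S)$ units of money in each future state $s$. She has $w_0=1+\delta/2$.
\item A \emph{messenger} targets $g_s$. She needs $2S$ units of $g'_s$, and one unit of money in each future state other than $s$. She has $w_0=2S(1+\delta)+\delta/8$.
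\end{itemize}

\noindent{\bf Regulators.}
Each signal good $g$, in state $s$, has a regulator. Let $n_g$ be the total need for $g$, and let $M=n_g+6$. The regulator owns enough of $g$ to make its total endowment $M+n_g+1$. She has two segments of length $M$ for $g$, with slopes $1+\delta$ and $1$. She owns $4M+2$ units of $m_s$ and one unit of every other money. Her utility for money is linear, with slope $1$ in state $s$ and $\varepsilon$ elsewhere.

\medskip\noindent{\bf Investors.}
An investor owns one unit of money in every state and values only money, linearly with slope $1$. The \emph{founder} is like an investor, but also owns all the firms. If there are $n_0$ relays, regulators and founders in all, we add $\lceil n_0/\varepsilon\rceil$ investors.

\medskip
For small $\delta$, every relay has $w_0\ge1/2$, and the sufficiency conditions hold.

\subsection{Equilibrium characterization}

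Fix an $\varepsilon$-equilibrium. Let $T=\{t(z):z\in\R^J\}$, and let $L$ be the column span of $V$. We do not assume that $V$ has rank $J$.

\begin{lemma}\label{lem.basic}
\begin{enumerate}
\item[(a)] Every $t\in T$ satisfies $|\sum_{s=0}^St_s|\le O(\varepsilon)\|t\|$. The transfer of every agent has size $O(1)$.
\item[(b)] Every signal good has $1-\varepsilon\le p_g\le1+\delta+\varepsilon$. The amounts $x_1,x_2$ that its regulator buys on her two segments maximize $(1+\delta-p_g)x_1+(1-p_g)x_2$ over $[0,M]^2$, up to $\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with the upper bound on $p_g$. If $p_g\ge1$, at most $\varepsilon$ units of $g$ are unsold. Relays buy at most $n_g+4$ units, so the regulator buys at least one. Replacing this unit by money would gain her at least $p_g-1-\delta$. Hence $p_g\le1+\delta+\varepsilon$. It follows that all incomes are $O(1)$.

Every agent's transfer is thus at least $-O(1)$ in each state. By (E4), the transfers of the investors, summed over investors and states, are at most $O(n_0)$. So some investor has utility at most $S+1+O(\varepsilon)$. For $t\in T$ with $\|t\|=1$, she could choose either $t$ or $-t$ and obtain $S+1\pm\sum_st_s$. By (E3), $|\sum_st_s|=O(\varepsilon)$. This inequality and the lower bound on each coordinate show that every agent's transfer has size $O(1)$, proving (a).

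Now consider the regulator of a good $g$ in state $s$. By (a), she gets utility $O(\varepsilon)$ from the other states. If her transfer in state $s$ were below $-1$, she would gain at least $1-O(\varepsilon)$ by not trading shares. So she has at least $4M$ to spend in state $s$. She can therefore buy any $(x_1,x_2)\in[0,M]^2$ and spend the rest on money, which gives the maximization property. Finally, (E5) gives $x_1+x_2\le M+n_g+1+\varepsilon\le2M-1$. One more unit would gain her at least $1-p_g$, so $p_g\ge1-\varepsilon$.
\end{proof}

The \emph{super-replication cost} of a claim $h$ is
\[
c(h)=\min\{-t_0:\ t\in T,\ t_s\ge h_s\text{ for all }s\ge1\}.
\]
It is positively homogeneous. Buying about one share of firm $1$ gives a transfer $t^\circ$ with $1\le t^\circ_s\le1+O(\varepsilon)$ for all $s\ge1$. We call it the \emph{bond}. By Lemma \ref{lem.basic}(a), it costs at most $2S$.

\begin{lemma}\label{lem.cost}
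For $\|h\|\le1$ the minimum is attained, $|c(h)|\le2S$, and
\[
\dist(h,L)-O(\varepsilon)\ \le\ c(h)-\sum_sh_s\ \le\ 3S\dist(h,L)+O(\varepsilon).
\]
Moreover, $c(0)=0$ and $c(e_s)\ge1/2$.
\end{lemma}

\begin{proof}
The bond is feasible. By Lemma \ref{lem.basic}(a), feasible transfers of cost at most $2S$ have size $O(1)$, so an optimal $t$ exists. Up to $O(\varepsilon)$, its cost exceeds $\sum_sh_s$ by $\sum_{s\ge1}(t_s-h_s)$, which is at least $\dist(h,L)$. This gives the lower bounds, and $c(0)=0$ follows by homogeneity. For the upper bound, buy the point of $L$ nearest to $h$, together with $\dist(h,L)$ bonds.
\end{proof}

Let $\sigma_g$ be the largest amount that the relay of $g$ can spend on $g$ while filling all her needs. From the definition of $c$, we have $\sigma_g=1+\delta\,v_g$, where
\begin{equation}\label{eq.v}
v_g=a_g-\sum_ka_{gk}y_k,\qquad v_h=\frac12-\frac{c(h)}{4S},\qquad v_{g_s}=\frac{1/8+2S(1-y_{g'_s})}{c(e_s)}
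\end{equation}
for gates, probes and messengers respectively. By Lemma \ref{lem.basic}(b), the last numerator is positive and all values $y$ lie in $[-1,2]$. So the $v_g$ are bounded independently of $\delta$, and we choose $\delta$ so that $1/2\le\sigma_g\le3/2$.

\begin{lemma}\label{lem.relay}
The relay of $g$ fills her needs up to $O(\varepsilon)$, and spends $\sigma_g\pm O(\varepsilon)$ on her target segment.
\end{lemma}

\begin{proof}
Suppose that she leaves a total of $\nu$ units of need unfilled and spends $\sigma'$ on her target. All relevant prices lie in $[1/2,2]$, and she gets utility $O(\varepsilon)$ from her segments of slope $\varepsilon$. Compare her choice with filling all needs and spending $\sigma_g$. By (E3),
\[
\sigma'-\sigma_g\ge25S\nu-O(\varepsilon).
\]
In the other direction, add $2\nu$ bonds to her transfer. This pays for the missing needs in every future state. So with $2\nu+4S\nu\le6S\nu$ more money today, she could fill all her needs and still spend $\sigma'$. One more unit of money today raises $\sigma_g$ by $1$ for a gate or probe, and by $1/c(e_s)\le2$ for a messenger. Hence $\sigma'-\sigma_g\le12S\nu$. The two inequalities give $\nu=O(\varepsilon)$ and $|\sigma'-\sigma_g|=O(\varepsilon)$.
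\end{proof}

\begin{lemma}\label{lem.price}
Every signal good satisfies $y_g=[v_g]\pm O(\sqrt\varepsilon)$.
\end{lemma}

\begin{proof}
A bounded number of relays need $g$. So by (E5) and Lemma \ref{lem.relay}, the regulator's purchases satisfy
\[
x_1+x_2-M=1-\sigma_g/p_g\pm O(\varepsilon).
\]
We apply Lemma \ref{lem.basic}(b). If $\sigma_g/p_g>1+\sqrt\varepsilon$, then $x_1\le M-\sqrt\varepsilon/2$, and so $\sigma_g>p_g\ge1+\delta-2\sqrt\varepsilon$. If $\sigma_g/p_g<1-\sqrt\varepsilon$, then $x_2\ge\sqrt\varepsilon/2$, and so $\sigma_g<p_g\le1+2\sqrt\varepsilon$. Otherwise $|p_g-\sigma_g|\le2\sqrt\varepsilon$. In each case, $p_g$ is within $O(\sqrt\varepsilon)$ of the point of $[1,1+\delta]$ nearest to $\sigma_g$.
\end{proof}

\subsection{Hardness}

Now let $S-J$ be odd, so that $d$ is even. Given an instance of \textsc{Lonely}, take $\Gamma$ and $D$ from Lemma \ref{lem.line}. Identify $\R^d$ with the subspace $H=\R^d\times\{0\}$ of $\R^S$. Let $\beta=1/K$ be small in terms of $S$ alone. We write $O_S(\cdot)$ when the hidden constant depends only on $S$. The constants are chosen in the order $\beta,\delta,\varepsilon$.

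The claims are the vectors $h\in H$ with $\|h\|=1$ whose coordinates are multiples of $\beta$. They include $e_1,\dots,e_d$. Consider the following circuit. It reads a grid value $\hat y_h$ for each claim. It also reads grid values that encode a point $\hat\xi\in X^{d-1}$, coordinate by coordinate, through the map $y\mapsto4y-2$.
\begin{enumerate}
\item Compute the estimates $\hat c(h)=4S(1/2-\hat y_h)$.
\item Let $\hat\omega$ be a claim minimizing $\hat c(h)-\sum_sh_s$. If the minimum exceeds $1/4$, let $\hat\omega=e_1$ instead.
\item Output the encoding of $\Gamma(\hat\omega,\hat\xi)$.
\item For $s=1,\dots,d$, output $1-\frac1{2S}\Big(\hat c(e_s)\big(\tfrac12+\tfrac14D_s(\hat\omega,\hat\xi)\big)-\tfrac18\Big)$.
\end{enumerate}
All outputs are rounded to the nearest point of $\Lambda$. Convert the circuit to a network by Lemma \ref{lem.net}. Identify the outputs of step 3 with the inputs that encode $\hat\xi$, and call the outputs of step 4 $y_{g'_1},\dots,y_{g'_d}$. The remaining inputs are the $y_h$. Make all $a_{gk}$ non-negative, and build the market. This takes polynomial time.

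\begin{lemma}\label{lem.main}
In any $\varepsilon$-equilibrium of this market, let $\xi\in X^{d-1}$ be the point encoded by the values $[y_g]$ of the identified variables. Then some $\xi^j$ reveals a solution. Moreover, the smallest singular value of $V$ is at least a positive constant.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.price}, the values $y_g$ form an $O(\sqrt\varepsilon)$-solution of the network, so Lemma \ref{lem.net} applies. By a \emph{run} we mean an evaluation of the circuit at a grid point within $2\beta$ of the true input values. By (\ref{eq.v}), every run has $\hat c(h)=c(h)\pm O_S(\beta)$ and $\|\hat\xi-\xi\|=O_S(\beta)$.

\medskip\noindent{\bf All runs see the same line.}
Let $L'$ be the span of the columns of $V$ other than the second. These columns are within $O(\varepsilon)$ of $\one,e_{d+2},\dots,e_S$. The latter vectors span a complement of $H$, and the projection onto $H$ along that complement is $t\mapsto(t_s-t_{d+1})_{s\le d}$, of norm $2$. So $L'$ is also a complement of $H$, and the projection $\Pi$ onto $H$ along $L'$ has norm at most $3$. Since $L'\subseteq L$, we have $\Pi L=L\cap H$, which has dimension at most one. For $h\in H$,
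\begin{equation}\label{eq.dist}
\dist(h,L)\le\dist(h,L\cap H)\le3\dist(h,L).
\end{equation}

If $L\cap H=\{0\}$, put $\omega=e_1$. By (\ref{eq.dist}), every claim is at distance at least $1/3$ from $L$. By Lemma \ref{lem.cost}, every run sets $\hat\omega=e_1$.

Otherwise $L\cap H=\R\omega$ with $\|\omega\|=1$, and some claim is within $\beta$ of $\omega$. By Lemma \ref{lem.cost}, the minimum in step 2 is at most $O_S(\beta)$. By the same lemma and (\ref{eq.dist}), $\dist(\hat\omega,\R\omega)=O_S(\beta)$. As $\|\hat\omega\|=\|\omega\|=1$, the vector $\hat\omega$ is within $O_S(\beta)$ of $\omega$ or of $-\omega$.

\medskip\noindent{\bf The dividend.}
The maps $\Gamma$ and $D$ are Lipschitz and even in $\omega$. So in both cases every run computes $\Gamma(\omega,\xi)$ and $D=D(\omega,\xi)$ up to $O_S(\beta)$. By Lemma \ref{lem.net} and step 3,
\[
\|\Gamma(\omega,\xi)-\xi\|=O_S(\beta)\le1/20 .
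\]
Since $1/2\le c(e_s)\le2S$, the expression in step 4 lies in $[0,1]$ when evaluated at the true values. So Lemma \ref{lem.net}, Lemma \ref{lem.price} and (\ref{eq.v}) give $y_{g_s}=\frac12+\frac14D_s\pm O_S(\beta)$. Hence the second column of $V$ is
\[
V_2=(1+\delta/2)\,\one+\tfrac\delta4\big(D+O_S(\beta)\big)+O(\varepsilon).
\]
We have $\|\Pi\one\|=O(\varepsilon)$, because $\Pi$ annihilates the first column. For small $\varepsilon$ it follows that
\[
\big\|\tfrac4\delta\,\Pi V_2-D\big\|=O_S(\beta).
\]
Now $\Pi V_2\in L\cap H\subseteq\R\omega$. So $\dist(D,\R\omega)<1/d$, and by Lemma \ref{lem.line}(a) some $\xi^j$ reveals a solution.

By Lemma \ref{lem.line}(b), $\|\Pi V_2\|\ge\delta/16$, and so $\dist(V_2,L')\ge\delta/48$. The entries of $V$ are bounded, and its other columns are close to fixed independent vectors. The bound on the singular value follows.
\end{proof}

\begin{theorem}\label{thm.hard}
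Fix $S>J\ge2$ with $S-J$ odd, for instance $S=3$ and $J=2$. There is a constant $\varepsilon>0$ such that computing an $\varepsilon$-equilibrium is PPA-complete. This holds even for markets with all of the following properties.
\begin{enumerate}
\item[(i)] There are only $J$ firms. All numbers come from a fixed finite set, and every agent and firm has a bounded number of segments.
\item[(ii)] An exact equilibrium exists. In every $\varepsilon$-equilibrium, the smallest singular value of $V$ is bounded below by a positive constant, and all trades $z^i$ are bounded by a constant.
\item[(iii)] There is no production, so that the market is an exchange economy with real assets.
\end{enumerate}
It also holds with (iii) replaced by the requirement that firms hold no endowments, so that all dividends are profits from SPLC production.
\end{theorem}

\begin{proof}
Membership is Theorem \ref{thm.member}. Hardness follows from Lemma \ref{lem.main}, since a revealed solution is found by rounding. Properties (i) and (iii) hold by construction. The bound on the $z^i$ follows from Lemmas \ref{lem.basic}(a) and \ref{lem.main}.

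For the rest of (ii), fix the market and use Theorem \ref{thm.member} to take approximate equilibria with errors tending to $0$. Their prices $p$, matrices $V$, bundles and trades are bounded. By Lemma \ref{lem.basic}(a), so are their share prices $q$. Pass to a convergent subsequence. The limit satisfies (E1), (E2), (E4), (E5) and affordability exactly. All incomes are positive. So a pair that is affordable in the limit, once scaled by any factor less than $1$, is affordable far enough along the sequence. Hence the limit satisfies (E3) exactly as well.

For the last statement, add a good called \emph{land} to every future state. The founder owns $J+1$ units of it, and nobody consumes it. Wherever a firm holds $a$ units of a good, give it instead a segment of capacity $1$ that converts land into that good at rate $a$. At least one unit of land is unused, so its price is at most $\varepsilon$. Thus each dividend is within $\varepsilon$ of the value of the former endowment. The supply of $g_s$ now lies between $M+n_{g_s}$ and $M+n_{g_s}+1$, which suffices for the proof of Lemma \ref{lem.basic}. That lemma and (E2) show that firm $2$ produces $1-O(\varepsilon)$ units of $g_s$. All the remaining arguments already allow for errors of order $\varepsilon$.
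\end{proof}

\begin{theorem}\label{thm.dich}
Fix $S\ge J\ge1$. For every sufficiently small constant $\varepsilon>0$, and also for $\varepsilon$ given in binary, computing an $\varepsilon$-equilibrium is PPA-complete if $J\ge2$ and $S-J$ is odd. It is PPAD-complete otherwise.
\end{theorem}

\begin{proof}
Given Theorems \ref{thm.member} and \ref{thm.hard}, it remains to prove PPAD-hardness. The following problem, \textsc{Pure-Circuit}, is PPAD-complete \cite{DFHMpure}. We are given a circuit, possibly with cycles, in which every node is the output of one gate. We must assign $0$, $1$ or $\bot$ to each node. A NOR gate must output $0$ if some input is $1$, and $1$ if both inputs are $0$. A PURIFY gate has two outputs. At least one of them must be in $\{0,1\}$, and both must equal the input if the input is in $\{0,1\}$.

Read non-Boolean values as $\bot$. The gates in the proof of Lemma \ref{lem.net} then turn an instance into a bounded network without inputs. Build its market with no probes, messengers or goods $g_s$, and let every firm be a copy of firm $1$. This is possible for all $S\ge J\ge1$, and Lemmas \ref{lem.basic} to \ref{lem.price} hold with the same proofs. By Lemma \ref{lem.price}, an $\varepsilon$-equilibrium solves the instance.
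\end{proof}

\begin{remark}
Membership in PPA is uniform in $S$ and $J$, whereas the oriented atlas of Lemma \ref{lem.orient} is constructed separately for each pair. We have not shown that the case of even $S-J$ remains in PPAD when $S$ and $J\ge2$ are part of the input.
\end{remark}

\end{document}
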